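# Calderón's problem for nonlinear conductivities: global uniqueness and the converse of the monotonicity principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet-to-Neumann map of $\operatorname{div}(\sigma(x,|\nabla u|)\nabla u)=0$ in the plane determines $\sigma(x,E)$ at all field strengths $E$, with no analyticity assumption and no prescribed form of the nonlinearity. This holds for uniformly elliptic saturating conductivities that are only measurable in $x$, which is a nonlinear Astala–Päivärinta theorem. It also holds for smooth degenerate or singular conductivities of any power growth. We further prove a nonlinear Runge theorem, and show that the planar monotonicity test is exact in nonlinear backgrounds, including the $p$-Laplacian. In dimensions $n\ge3$ we deduce uniqueness for smooth saturating conductivities from the recently announced solution of the smooth anisotropic Calderón problem.

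## 1. Introduction

Until Section 6, $\Omega\subset\mathbb R^2=\mathbb C$ is a bounded Lipschitz domain. Let $u_f$ solve
$$\operatorname{div}\mathcal A(x,\nabla u)=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega,$$
where $\mathcal A=\nabla_\xi W$ and $W(x,0)=0$. The main case is the isotropic one, $\mathcal A(x,\xi)=\sigma(x,|\xi|)\xi$. The Dirichlet-to-Neumann (DtN) map and the energy are
$$\langle\Lambda f,h|_{\partial\Omega}\rangle=\int_\Omega\mathcal A(x,\nabla u_f)\cdot\nabla h,\qquad \mathcal E(f)=\inf_{v|_{\partial\Omega}=f}\int_\Omega W(x,\nabla v).$$

Corbo Esposito, Faella, Piscitelli, Prakash and Tamburrino [CFPPT] study the recovery of $\sigma(x,E)$ from $\Lambda$. They show that $d\mathcal E=\Lambda$, so that $\mathcal E(f)=\langle\overline\Lambda f,f\rangle$ for their averaged DtN map $\overline\Lambda$, and that $\sigma_1\le\sigma_2$ implies $\mathcal E_1\le\mathcal E_2$. This leaves two basic questions. Do the data determine $\sigma$? Is the resulting monotonicity test for inclusions exact?

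### Previous results

For linear equations in the plane, Astala and Päivärinta [AP] proved uniqueness for bounded measurable conductivities. Astala, Lassas and Päivärinta [ALP] treated the anisotropic case.

For nonlinearities depending on both $x$ and $\nabla u$, the uniqueness theorems known to us are of two kinds.

- The first kind recovers Taylor coefficients in the gradient variable, and so determines the equation only when it is polynomial or analytic in that variable [HS, CFKKU, LW, WZ].
- The second kind prescribes the dependence on the gradient. The main example is $\gamma(x)E^{p-2}$, introduced in [SZ]. Smooth weights $\gamma$ are determined in the plane [CF] and, by recent work, for $n\ge3$ [QXZZ]; see also [LL] and the preprint of Colbrook cited in [QXZZ].

The monotonicity test of [TR] is exact in linear backgrounds [HU, M+], thanks to localized potentials [G]. For nonlinear backgrounds the best results are in [PMT]. They give the exact outer shape if the background is asymptotically linear and the contrast persists in that limit. For $p\ne2$, both [BHKS] and [PMT] obtain the convex hull, and require the inclusion to have the growth exponent of the background.

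### New results

A **law** is a map $\mathcal A(x,\xi)$, measurable in $x$ and $C^1$ in $\xi$, such that for some $\kappa\ge1$
$$\mathcal A(x,0)=0,\qquad D_\xi\mathcal A\text{ is symmetric},\qquad \kappa^{-1}I\le D_\xi\mathcal A\le\kappa I.$$
It is **saturating** if there is a matrix $A^\infty(x)$ with $t^{-1}\mathcal A(x,t\xi)\to A^\infty(x)\xi$ as $t\to\infty$, for a.e. $x$ and all $\xi$. In the isotropic case these conditions say that $\kappa^{-1}\le\partial_E(E\sigma)\le\kappa$ and that $\lim_{E\to\infty}\sigma(x,E)$ exists. For an orientation-preserving change of variables $\Phi$ put
$$\Phi^*\mathcal A(x,\xi)=\det D\Phi(x)\;D\Phi(x)^{-1}\mathcal A\big(\Phi(x),D\Phi(x)^{-T}\xi\big).$$

**Theorem 1 (measurable coefficients).** *Two saturating laws on $\Omega$ have the same DtN map if and only if $\mathcal A_1=\Phi^*\mathcal A_2$ for a quasiconformal homeomorphism $\Phi$ of $\mathbb C$ that is the identity outside $\Omega$. If both are isotropic and $\Lambda_1=\Lambda_2$, then $\sigma_1(x,E)=\sigma_2(x,E)$ for a.e. $x$ and all $E>0$.*

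A positive $\sigma\in C^\infty(\overline\Omega\times(0,\infty))$ is **regular** on $\overline\Omega$ if $m=E\,\partial_E\sigma/\sigma$ and $\beta=\nabla_x\sigma/\sigma$ satisfy
$$\kappa^{-1}\le1+m\le\kappa,\qquad|\beta|\le\kappa .$$
This includes every finite sum $\sum_k\theta_k(x)E^{p_k-2}$ with $p_k>1$ and smooth positive $\theta_k$. No asymptotics at $E=0$ or $E=\infty$ are required.

**Theorem 2 (general growth).** *Let $\Omega$ be smooth and simply connected. If $\sigma_1,\sigma_2$ are regular on $\overline\Omega$ and $\Lambda_1f=\Lambda_2f$ for all smooth $f$, then $\sigma_1=\sigma_2$.*

**Theorem 3 (nonlinear Runge approximation).** *Let $\mathcal A$ be a law, $\Gamma\subset\partial\Omega$ a nonempty relatively open set, and $K\subset\Omega$ a compact set with $\Omega\setminus K$ connected. If $w$ solves the equation near $K$, there are $f_k$ supported in $\Gamma$ such that $u_{f_k}\to w$ in $H^1$ of a neighbourhood of $K$.*

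For the monotonicity test, let $W_0$ and $W_1$ be the energy densities of a background and of an inclusion material. For $V\subset\Omega$, let $\mathcal E_V$ be the energy with density $W_1$ on $V$ and $W_0$ elsewhere. We consider two settings.

**(i)** Both materials are laws. The data $f$ are supported in a fixed nonempty open set $\Gamma\subset\partial\Omega$.

**(ii)** The background $\sigma_0$ is regular on a closed disc containing $\overline\Omega$. The inclusion current $E\sigma_1(x,E)$ is measurable in $x$, continuous and increasing in $E$, and lies between positive constants for each fixed $E>0$. The data $f$ are traces of $C^1(\overline\Omega)$ functions.

**Theorem 4 (converse of the monotonicity principle).** *In either setting, suppose that $W_1\ge W_0$ and that $W_1(x,\cdot)\not\equiv W_0(x,\cdot)$ for a.e. $x$. Let $V\subset\Omega$ be compact with $\Omega\setminus V$ connected, and let $T\subset\Omega$ be open. Then*
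$$T\subset V\iff\mathcal E_T(f)\le\mathcal E_V(f)\ \text{ for all }f.$$
*If instead $W_1\le W_0$, the same holds with the energy inequality reversed.*

So the test recovers nonconvex shapes in a $p$-Laplace background, whatever the growth of the inclusion. The contrast may be confined to an arbitrarily short interval of field strengths.

Theorems 1–4 rely only on published results. Theorem 5, on $n\ge3$, also uses the preprint [O1]. According to [O2], the analogue of Theorem 1 in three dimensions fails even for linear equations. We do not know whether saturation can be dropped from Theorem 1, and we do not prove uniqueness for measurable weights when $p\neq2$.

### Method

Linearizing at a solution and applying [ALP] gives a change of variables that depends on the solution. As in [SU], the task is to remove this dependence. With measurable coefficients a second linearization is unavailable. We use instead a degree argument in a two-parameter family of entire solutions. It was suggested by positivity of intersections for pseudoholomorphic curves and by the Kowalski–Słodkowski theorem [KS]. Families of this kind are studied in [ACFJ]. Theorem 3 then shows that all field strengths are probed. Its proof adapts the fixed point method for approximate controllability [FPZ].

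## 2. Preliminaries

We use standard facts about quasiregular maps from [AIM]. Let $R$ be rotation by $\pi/2$. Laws are extended by $\mathcal A(x,\xi)=\xi$ outside $\Omega$. In Sections 2–4, $\mathbb D$ is a disc containing $\overline\Omega$.

A solution $u$ on a simply connected set has a conjugate $\tilde u$ with $\nabla\tilde u=R\mathcal A(x,\nabla u)$. We call $u+i\tilde u$ a *complex potential*.

If $\Phi$ is quasiconformal, then $\Phi^*\mathcal A$ is a law, and it is saturating when $\mathcal A$ is. Since $M^TRM=(\det M)R$ for every $2\times2$ matrix $M$, composition with $\Phi$ takes complex potentials of $\mathcal A$ to those of $\Phi^*\mathcal A$. If $\Phi$ is the identity outside $\Omega$, a change of variables shows that the DtN map is unchanged. This proves the "if" part of Theorem 1.

### Entire solutions

For $a\in\mathbb C$ there is a solution $u_a$ on $\mathbb C$, unique up to a constant, with $\nabla(u_a-\operatorname{Re}(az))\in L^2(\mathbb C)$. This is the Browder–Minty theorem in the space $\{\nabla\varphi\in L^2\}/\mathbb R$. Its complex potential $F_a$ is holomorphic outside $\overline\Omega$, with $F_a'-a$ square integrable there. We can therefore normalize it by
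$$F_a(z)=az+O(1/z).$$

Let $a\ne b$. The Jacobian of $F_a-F_b$ is
$$\big(\mathcal A(x,\nabla u_a)-\mathcal A(x,\nabla u_b)\big)\cdot(\nabla u_a-\nabla u_b)\ge c(\kappa)\,|D(F_a-F_b)|^2 .$$
Thus $F_a-F_b$ is quasiregular with a simple pole at infinity. Hence **$F_a-F_b$ is a homeomorphism of $\mathbb C$**.

The quotients $(F_a-F_b)/(a-b)$ are uniformly quasiconformal, conformal outside $\overline{\mathbb D}$, and equal to $z+O(1/z)$. Such maps form a compact family $\mathcal P$ under locally uniform convergence. In particular $a\mapsto F_a(z)$ is Lipschitz, locally uniformly in $z$.

For a linear law, $F_c$ is real-linear in $c$, and
$$\det\big[c\mapsto F_c(y)-F_c(y')\big]>0\qquad\text{whenever }y\ne y'.\tag{1}$$
Indeed, the determinant is nonzero because $F_c$ is injective for $c\neq0$. It is continuous on the connected set $\{y\ne y'\}$, and it is positive when $y'$ is fixed and $y$ is large.

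**Lemma 2.1.** *Let $\mathcal A_k\to\mathcal A$ for a.e. $x$ and all $\xi$, where all are laws with the same $\kappa$. Then $u^k_f\to u_f$ in $H^1(\Omega)$, $\Lambda_kf\to\Lambda f$, and $F^k_a\to F_a$ locally uniformly.*

*Proof.* In either the Dirichlet problem or the entire problem, testing with $u^k-u$ gives
$$\|\nabla(u^k-u)\|_{L^2}\le\kappa\|\mathcal A_k(\cdot,\nabla u)-\mathcal A(\cdot,\nabla u)\|_{L^2(\Omega)}.$$
The right side tends to zero by dominated convergence, so the currents also converge in $L^2$. Compactness of $\mathcal P$ and the normalization give the last assertion. ∎

### Linearization

For a solution $u$, define the *shifted law*
$$\mathcal A^u(x,\xi)=\mathcal A(x,\nabla u(x)+\xi)-\mathcal A(x,\nabla u(x)).$$
Since $|\mathcal A^u-\mathcal A|\le2\kappa|\nabla u(x)|$, shifting preserves saturation and the matrix $A^\infty$.

The law $t^{-1}\mathcal A^{u_f}(x,t\xi)$ has solutions $t^{-1}(u_{f+th}-u_f)$ and DtN map $h\mapsto t^{-1}(\Lambda(f+th)-\Lambda f)$. If $u_f$ is replaced by $u_a$, its entire potentials are $t^{-1}(F_{a+tc}-F_a)$. Applying Lemma 2.1 as $t\to0$ and as $t\to\infty$ gives three facts.

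**(a)** $\Lambda$ determines the DtN map of the linear law $A_f=D_\xi\mathcal A(x,\nabla u_f)$. The derivative of $u_f$ in the direction $h$ is the $A_f$-solution with boundary values $h$.

**(b)** The map $a\mapsto F_a(z)$ is differentiable everywhere. Its differential is $c\mapsto V_{a,c}(z)$, where $V_{a,c}$ are the entire potentials of the linear law $D_\xi\mathcal A(x,\nabla u_a)$.

**(c)** For a saturating law, $\Lambda$ determines the DtN map of $A^\infty$. Moreover $F_a(z)=F_a^\infty(z)+o(|a|)$ as $a\to\infty$, where $F^\infty_a$ are the entire potentials of $A^\infty$.

In (b) and (c), the Lipschitz bound in $a$ makes the convergence along rays uniform in the direction.

### The linear theorem

We use the following result.

> **[ALP, Theorem 1].** If two bounded measurable, symmetric, uniformly elliptic matrices on a disc have the same DtN map, then $A_1=\Phi^*A_2$ for a quasiconformal self-map $\Phi$ of the disc fixing the boundary pointwise.

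**Lemma 2.2.** *If two laws have the same DtN map on $\Omega$, then $u^1_a=u^2_a$ outside $\Omega$. If they are also linear, there is a quasiconformal $\Phi$, equal to the identity outside $\Omega$, with $A_1=\Phi^*A_2$ and $F^1_c=F^2_c\circ\Phi$ for all $c$.*

*Proof.* Take a solution for the first law on $\mathbb C$ or on $\mathbb D$. Replace it in $\Omega$ by the solution for the second law with the same trace. Since $\Lambda_1=\Lambda_2$, the result is a weak solution for the second law. This proves the first claim, and shows that the DtN maps on $\mathbb D$ agree.

In the linear case, take $\Phi$ from [ALP] and extend it by the identity. Uniqueness of entire solutions gives $F^1_c=F^2_c\circ\Phi$. For $x\notin\Omega$ we get $\operatorname{Re}\big(F_c^2(\Phi(x))-F_c^2(x)\big)=0$ for all $c$. By (1), $\Phi(x)=x$. ∎

## 3. Runge approximation and the monotonicity test

Let $U\subset\mathbb R^2$ be bounded and open. Let $\mathcal M$ be the set of measurable symmetric matrices on $U$ with $\kappa^{-1}I\le A\le\kappa I$. Write $S_A:H^{-1}(U)\to H^1_0(U)$ for the inverse of $-\operatorname{div}A\nabla$.

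By Spagnolo's theorem [S], $\mathcal M$ is compact in the topology of $G$-convergence, in which each map $A\mapsto S_Ag\in L^2(U)$ is continuous. Convergence in $L^1$ implies $G$-convergence.

**Lemma 3.1.** *Let $\omega\subset O\subset U$ be nonempty open sets with $O$ connected. Let $w_A\in H^1_0(U)$ depend $L^2$-continuously on $A\in\mathcal M$, with $\operatorname{div}(A\nabla w_A)$ compactly supported in $O$. For every $\varepsilon>0$ there is a continuous map $s:\mathcal M\to L^2(\omega)$, with values in the convex hull of a finite set, such that*
$$\|S_As(A)-w_A\|_{L^2(U\setminus O)}<\varepsilon\qquad\text{for all }A\in\mathcal M.$$

*Proof.* Fix $A$, and let $\varphi\in L^2(U\setminus O)$ be orthogonal to $S_AL^2(\omega)$. Then $\psi=S_A\varphi$ vanishes on $\omega$ and solves the homogeneous equation in $O$. Locally in $O$ it is the real part of a quasiregular map, so unique continuation gives $\psi=0$ in $O$. Hence
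$$\int\varphi\, w_A=-\langle\operatorname{div}(A\nabla w_A),\psi\rangle=0 .$$
By Hahn–Banach, some $s\in L^2(\omega)$ satisfies the required inequality for this $A$.

The inequality is an open condition on $A$. By compactness there are $s_1,\dots,s_N$ such that the continuous functions
$$\rho_i(A)=\big(\varepsilon-\|S_As_i-w_A\|_{L^2(U\setminus O)}\big)_+$$
have no common zero. Take $s(A)=\sum\rho_i(A)s_i/\sum\rho_i(A)$. ∎

**Proof of Theorem 3.** Choose a disc $B$ centred on $\Gamma$ with $\overline B\cap\partial\Omega\subset\Gamma$ and $\overline B\cap K=\emptyset$. Put $U=\Omega\cup B$, and choose a disc $\omega\Subset B\setminus\overline\Omega$.

Multiplying $w$ by a cutoff equal to one near $K$, we may assume that $w\in H^1_0(U)$ and that $g=\operatorname{div}\mathcal A(x,\nabla w)$ has compact support in the connected set $U\setminus K$. Choose a connected open set $O\Subset U\setminus K$ containing $\omega$ and $\operatorname{supp}g$. Let $s(\cdot)$ be given by Lemma 3.1 with $w_A=-S_Ag$.

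For $q\in L^2(\omega)$, let $u\in H^1_0(U)$ solve $-\operatorname{div}\mathcal A(x,\nabla u)=q$, and set
$$A[q]=\int_0^1D_\xi\mathcal A\big(x,\nabla w+t\nabla(u-w)\big)\,dt\in\mathcal M.$$
Then $u-w=S_{A[q]}(q+g)$, and $q\mapsto A[q]$ is continuous into $L^1$. By Brouwer's theorem, $q\mapsto s(A[q])$ has a fixed point. For this $q$,
$$\|u-w\|_{L^2(U\setminus O)}<\varepsilon .$$

The function $u-w$ solves a homogeneous uniformly elliptic equation in $U\setminus\overline O$. Caccioppoli's inequality bounds its $H^1$ norm by $C\varepsilon$ on a fixed neighbourhood of $K$. Finally, $u$ solves the equation in $\Omega$, and its trace is supported in $\Gamma$. ∎

**Proposition 3.2 (nonlinear localized potentials).** *Let the background be as in setting (i) or (ii). Let $V\subset\Omega$ be compact, possibly empty, with $\Omega\setminus V$ connected. Let $\Psi(x,\xi)\ge0$ be measurable in $x\in\Omega\setminus V$ and continuous in $\xi$, with $\Psi(x,\cdot)\not\equiv0$ on a set of positive measure. In setting (ii), assume that $\Psi$ is radial in $\xi$. Then there are background solutions $u_k$ with admissible data such that*
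$$\nabla u_k\to0\ \text{ on }V,\qquad\liminf_{k\to\infty}\int_{\Omega\setminus V}\Psi(x,\nabla u_k)>0.$$
*The convergence is in $L^2$ in setting (i) and uniform in setting (ii).*

*Proof.* There are $\xi_0\ne0$, $\delta>0$ and a set $N\subset\Omega\setminus V$ of positive measure such that $\Psi(x,\xi)\ge\delta$ for $x\in N$ and $|\xi-\xi_0|\le\delta$. Let $x_1\in N$ be a density point of $N$, and write $B_r=B(x_1,r)$.

*Setting (i).* We may assume that $x_1$ is a Lebesgue point of the bounded function $\mathcal A(\cdot,\xi_0)$. Let $w$ solve the equation in $B_{2r}\Subset\Omega\setminus V$ with boundary values $\xi_0\cdot x$. Testing with $w-\xi_0\cdot x$ gives
$$\|\nabla w-\xi_0\|_{L^2(B_{2r})}\le\kappa\|\mathcal A(\cdot,\xi_0)-\mathcal A(x_1,\xi_0)\|_{L^2(B_{2r})}=o(r).$$
So for small $r$ we have $|\nabla w-\xi_0|<\delta/2$ on a subset of $N\cap B_r$ of positive measure. Put $w=0$ near $V$, and apply Theorem 3 with $K=V\cup\overline B_r$.

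*Setting (ii).* The equation may degenerate, so we solve for the logarithm of the gradient. Let $\sigma=\sigma_0$ be regular on $\overline{\mathbb D}$. Write $E=e^\ell$, $\tau=(\cos\theta,\sin\theta)$ and $\tau^\perp=R\tau$. For continuous $\ell,\theta\in H^1$, the chain rule gives
$$\operatorname{curl}(E\tau)=E\,(\partial_\tau\theta-\partial_{\tau^\perp}\ell),\qquad
\operatorname{div}(\sigma E\tau)=\sigma E\,\big((1+m)\partial_\tau\ell+\beta\cdot\tau+\partial_{\tau^\perp}\theta\big).$$
Hence $E\tau$ is the gradient of a solution in $\mathbb D$ if
$$\nabla\theta=-R(A\nabla\ell+G),\qquad A=I+m(x,E)\,\tau\otimes\tau,\quad G=(\beta(x,E)\cdot\tau)\,\tau .\tag{2}$$
Here $\kappa^{-1}I\le A\le\kappa I$ and $|G|\le\kappa$, whatever $\ell$ and $\theta$ are.

Take discs $\mathbb D\Subset\mathbb D_1\Subset U$, $\omega\Subset U\setminus\overline{\mathbb D}_1$ and $B=B_r\Subset\Omega\setminus V$. Take $\chi\in C_c^\infty(\Omega\setminus\overline B)$ equal to one near $V$. The set $U\setminus(V\cup\overline B)$ is connected. Choose a connected open set $O$, relatively compact in it, that contains $\omega$ and $\operatorname{supp}\nabla\chi$. For $k\in\mathbb N$, let $s_k(\cdot)$ be given by Lemma 3.1 with $w_A=-k\chi$ and $\varepsilon=1$.

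Given $(\ell,\theta)\in C(\overline{\mathbb D})^2$, define $A$ and $G$ by (2) in $\mathbb D$, and put $A=I$, $G=0$ elsewhere. Set
$$\zeta=S_As_k(A)+S_A\operatorname{div}G .$$
Then $A\nabla\zeta+G$ is divergence free in $\mathbb D_1$. So we may define $(\ell',\theta')$ by
$$\ell'=\zeta-\zeta(x_1)+\log|\xi_0|,\qquad\nabla\theta'=-R(A\nabla\zeta+G),\quad\theta'(x_1)=0 .$$

For fixed $k$, Meyers' estimate [Me] bounds $(\ell',\theta')$ in $W^{1,q}(\mathbb D)$ for some $q>2$, independently of $(\ell,\theta)$. The map $(\ell,\theta)\mapsto(\ell',\theta')$ therefore has relatively compact range in $C(\overline{\mathbb D})^2$. It is continuous, because uniform convergence of $A$ and $G$ implies $H^1$ convergence of $\zeta$. Schauder's theorem gives a fixed point, and hence a solution $u_k\in C^1(\overline{\mathbb D})$ with $|\nabla u_k|=e^{\ell}$.

The function $S_As_k(A)+k\chi$ solves the homogeneous equation in $U\setminus\overline O$ and has $L^2$ norm at most one there. By the De Giorgi–Nash estimates, both it and $S_A\operatorname{div}G$ are bounded in $C^\alpha(V\cup\overline B)$ independently of $k$. Therefore
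$$|\nabla u_k|\le Ce^{-k}\ \text{ on }V,\qquad\big|\log|\nabla u_k(x)|-\log|\xi_0|\big|\le C|x-x_1|^\alpha\ \text{ on }B.$$
Thus $\Psi(x,\nabla u_k)\ge\delta$ on $N\cap B_\rho$, for some $\rho>0$ independent of $k$. ∎

**Proof of Theorem 4.** If $T\subset V$, the energy densities are ordered, and so are the energies.

For the converse, let $u$ be a background solution with trace $f$ and current $j=\mathcal A_0(x,\nabla u)$. Write $W^*$ for the Legendre transform in $\xi$. For every measurable $Y\subset\Omega$,
$$\int_Y(W_0^*-W_1^*)(x,j)\ \le\ \mathcal E_Y(f)-\mathcal E_\emptyset(f)\ \le\ \int_Y(W_1-W_0)(x,\nabla u).\tag{3}$$
The upper bound follows by using $u$ as a competitor. For the lower bound, apply $W(x,\nabla v)\ge j\cdot\nabla v-W^*(x,j)$ to any competitor $v$, where $W$ is the density of $\mathcal E_Y$. Then use $\int j\cdot\nabla v=\int j\cdot\nabla u$ and $j\cdot\nabla u=W_0(x,\nabla u)+W_0^*(x,j)$.

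Suppose $T\not\subset V$, so that $T\setminus V$ has positive measure. Apply Proposition 3.2 with
$$\Psi=\mathbf 1_{T\setminus V}\,(W_0^*-W_1^*)(x,\mathcal A_0(x,\xi))\ \text{ if }W_1\ge W_0,\qquad\Psi=\mathbf 1_{T\setminus V}\,(W_0-W_1)(x,\xi)\ \text{ if }W_1\le W_0.$$
The first function is nontrivial because $\mathcal A_0(x,\cdot)$ is onto and the Legendre transform is injective on finite convex functions.

Let $f_k$ be the traces of the resulting solutions. For $Y=V$, both outer terms in (3) tend to zero. In setting (i) this follows from the quadratic bounds on $W_i$ and $W_i^*$. In setting (ii), $\nabla u_k$ and the currents tend to zero uniformly on $V$, and $W_i(x,\xi)+W_i^*(x,\xi)\le C|\xi|$ for small $\xi$. Hence $\mathcal E_V(f_k)-\mathcal E_\emptyset(f_k)\to0$.

For $Y=T$, (3) shows that $\mathcal E_T(f_k)-\mathcal E_\emptyset(f_k)$ has positive lower limit in the first case and negative upper limit in the second. In both cases the test inequality fails for large $k$. ∎

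## 4. Proof of Theorem 1

The main step shows that agreement of two laws at infinite field forces agreement of their linearizations at zero field.

**Proposition 4.1.** *If two saturating laws satisfy $\Lambda_1=\Lambda_2$ and $A_1^\infty=A_2^\infty$, then $D_\xi\mathcal A_1(x,0)=D_\xi\mathcal A_2(x,0)$ a.e.*

*Proof.* By Lemma 2.2, $u^1_a$ and $u^2_a$ have the same trace on $\partial\Omega$. By (a), the linear laws $D_\xi\mathcal A_j(x,\nabla u^j_a)$ have the same DtN map. Lemma 2.2 gives a quasiconformal map $\Phi_a$ relating them, with
$$V^1_{a,c}=V^2_{a,c}\circ\Phi_a .$$
Since $u^j_0=0$, it suffices to show that $\Phi_0$ is the identity.

Fix $x\in\Omega$ and put $Y(a)=\Phi_a(x)$. We use no regularity of $Y$. For $y\in\mathbb C$, define a Lipschitz map of the parameter plane by
$$T_y(a)=F^2_a(y)-F^1_a(x).$$
It is jointly continuous in $(y,a)$. By (b),
$$DT_y(a)\,c=V^2_{a,c}(y)-V^2_{a,c}(Y(a)).$$
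Together with (1), this gives the dichotomy
$$DT_y(a)=0\ \text{ if }y=Y(a),\qquad\det DT_y(a)>0\ \text{ if }y\ne Y(a).\tag{4}$$
The sets $\{Y=y\}=\{DT_y=0\}$ are measurable and disjoint, so only countably many of them have positive measure. Call $y$ *good* if $y\ne x$ and $\{Y=y\}$ is null. Good points are dense.

*Step 1: if $y\neq x$, almost every value of $T_y$ is taken exactly once.* By (c) and the equality $A^\infty_1=A^\infty_2$,
$$T_y(a)=F^\infty_a(y)-F^\infty_a(x)+o(|a|).\tag{5}$$
By (1), the main term is a linear map of positive determinant. Thus $T_y$ is proper and has degree one.

For a Lipschitz map and almost every value $w$, the Jacobian is nonzero at all preimages of $w$, and the degree is the sum of its signs there. By (4), every such sign is positive. So there is exactly one preimage.

*Step 2: $Y$ is constant.* Suppose $Y(a)\ne Y(b)$. Since $F^2_a-F^2_b$ is onto, it takes the value $F^1_a(x)-F^1_b(x)$ at some point $y_1$. Equivalently,
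$$T_{y_1}(a)=T_{y_1}(b)=:w_0 .$$
Interchanging $a$ and $b$ if necessary, we may assume $y_1\ne Y(a)$. Then $\det DT_{y_1}(a)>0$. So there are $\delta>0$ and a closed disc $\Delta$, centred at $a$ and not containing $b$, such that
$$|T_{y_1}-w_0|\ge3\delta\ \text{ on }\partial\Delta,\qquad\deg(T_{y_1},\Delta,w_0)=1 .$$

Choose a good $y$ near $y_1$, and a small disc $\Delta'$ centred at $b$ and disjoint from $\Delta$, such that
$$|T_y-T_{y_1}|<\delta\ \text{ on }\partial\Delta,\qquad|T_y-w_0|<\delta\ \text{ on }\Delta'.$$
By homotopy invariance of the degree, $T_y(\Delta)\supset B(w_0,\delta)\supset T_y(\Delta')$. So every point of $T_y(\Delta')$ has at least two preimages. Since $y$ is good, $\det DT_y>0$ a.e., and the area formula shows that $T_y(\Delta')$ has positive measure. This contradicts Step 1.

*Step 3: the constant is $x$.* Let $Y\equiv y_0$. By (4), $T_{y_0}$ is constant. By (5) and (1), this forces $y_0=x$. Hence $\Phi_0(x)=x$. ∎

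**Proof of Theorem 1.** Suppose $\Lambda_1=\Lambda_2$. By (c) and Lemma 2.2, $A_1^\infty=\Phi^*A_2^\infty$ for a quasiconformal $\Phi$ equal to the identity outside $\Omega$. If both laws are isotropic, both limits are scalar matrices. Then $\Phi$ is conformal, and so it is the identity.

Replace $\mathcal A_2$ by $\Phi^*\mathcal A_2$, so that $A_1^\infty=A_2^\infty$. It remains to prove that $\mathcal A_1=\mathcal A_2$.

For any $f$, the shifted laws $\mathcal A_j^{u^j_f}$ have the same DtN map $h\mapsto\Lambda(f+h)-\Lambda f$ and the same limit at infinity. Proposition 4.1 gives
$$D_\xi\mathcal A_1(x,\nabla u^1_f)=D_\xi\mathcal A_2(x,\nabla u^2_f)\quad\text{a.e.}$$
By (a), the map $t\mapsto u^1_{tf}-u^2_{tf}$ has zero derivative, so $u^1_f=u^2_f$.

Thus $\Psi=|D_\xi\mathcal A_1-D_\xi\mathcal A_2|$ satisfies $\Psi(x,\nabla u^1_f)=0$ a.e. for every $f$. Proposition 3.2, in setting (i) with $V=\emptyset$, shows that $\Psi(x,\cdot)\equiv0$ for a.e. $x$. Since $\mathcal A_j(x,0)=0$, the laws coincide. ∎

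## 5. Proof of Theorem 2

The Riemann map $\phi$ from the unit disc to $\Omega$ is a diffeomorphism up to the boundary. It replaces $\sigma$ by $\sigma(\phi(x),E/|\phi'(x)|)$, which is again regular. So we assume that $\Omega$ is the unit disc $\mathbb D$.

**Lemma 5.1.** *Let $u\in C^\infty(\overline{\mathbb D})$ solve $\operatorname{tr}(MD^2u)+\beta\cdot\nabla u=0$, where $M$ is symmetric, $\kappa^{-1}I\le M\le\kappa I$ and $|\beta|\le\kappa$. If $u=a\cdot x$ on $\partial\mathbb D$, then $C^{-1}|a|\le|\nabla u|\le C|a|$ on $\overline{\mathbb D}$, with $C=C(\kappa)$.*

*Proof.* Let $|a|=1$. The planar $C^{1,\alpha}$ estimate for bounded measurable coefficients ([BN], [GT, Ch. 12]) gives $\|u\|_{C^{1,\alpha}(\overline{\mathbb D})}\le C$. Harnack's inequality and Hopf's barrier, applied to $1\mp u$, give $a\cdot\nabla u\ge c(\kappa)>0$ at the two points $\pm a$.

By Hölder continuity, $|\nabla u|$ is bounded below on boundary arcs of fixed length about $\pm a$. On the rest of the circle the tangential derivative is bounded below in modulus. So $|\nabla u|\ge c(\kappa)$ on $\partial\mathbb D$.

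On the circle, $\nabla u$ and $a$ have the same tangential component, which vanishes only at $\pm a$. Hence $\nabla u$ is never a negative multiple of $a$, and its winding number is zero.

By the Bers–Nirenberg representation [BN], $u_z=e^sg$, where $s$ is continuous on $\overline{\mathbb D}$, $|s|\le C(\kappa)$, and $g$ is quasiregular. By the argument principle, $g$ has no zeros. The minimum modulus principle gives the lower bound in $\mathbb D$. ∎

*Step 1: a family of solutions without critical points.* In this section, $u^j_a$ denotes the solution with boundary values $a\cdot x$, for $a\ne0$. We claim that it is smooth and that
$$C^{-1}|a|\le|\nabla u^j_a|\le C|a|.\tag{6}$$

Replace $\sigma(x,E)$ by $\sigma(x,e^{\rho(\log E)})$. Here $\rho$ is smooth, $0\le\rho'\le1$, $\rho$ is constant near $\pm\infty$, and $\rho(t)=t$ when $|a|/2C\le e^t\le2C|a|$. The new conductivity is regular with the same $\kappa$. Its equation is smooth and uniformly elliptic, so it has a smooth solution [GT, Theorem 15.11].

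This solution satisfies Lemma 5.1 with $M=I+m\,\tau\otimes\tau$, where $\tau$ is the direction of the gradient. So the truncation is inactive. By uniqueness the solution is $u^j_a$, which proves the claim.

By the implicit function theorem, solutions depend smoothly on the data near $a\cdot x$. Hence the smooth matrices $A^j_a=D_\xi\mathcal A_j(x,\nabla u^j_a)$ have the same DtN map. By [ALP], $A^1_a=\Phi_a^*A^2_a$ with $\Phi_a$ fixing the circle. Let $F^j_a$ be the complex potentials, with imaginary part vanishing at the point $1$. Their derivatives in $a$ are complex potentials for $A^j_a$, so
$$\partial_{a_k}F^1_a=(\partial_{a_k}F^2_a)\circ\Phi_a,\qquad k=1,2.\tag{7}$$

The map $v^j_a=(\partial_{a_1}u^j_a,\partial_{a_2}u^j_a)$ is the identity on the circle, and it maps $\mathbb D$ into $\mathbb D$ by the maximum principle. Lemma 5.1, applied to the linearized equation, shows that its Jacobian never vanishes. So it is a diffeomorphism of $\overline{\mathbb D}$. Therefore $\Phi_a=(v^2_a)^{-1}\circ v^1_a$ is smooth in $(a,x)$.

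*Step 2: $\Phi_a$ does not depend on $a$.* Fix $x\in\mathbb D$, and put $\xi(a)=\nabla u^1_a(x)$ and $Y(a)=\Phi_a(x)$. The Jacobian matrix of $\xi$ is $Dv^1_a(x)^T$. By (6), $\xi$ is a proper local diffeomorphism of $\mathbb C\setminus\{0\}$. It is therefore a finite covering: $\xi=\zeta^d$ for some $d\ge1$ and some diffeomorphism $a\mapsto\zeta(a)$ of $\mathbb C\setminus\{0\}$.

Use $\xi$ as a local parameter, and write $\partial_k=\partial/\partial\xi_k$. Identity (7) holds with $\partial_k$ in place of $\partial_{a_k}$. Differentiate it once more and use the symmetry of second derivatives. If $X=D\Phi_a(x)^{-1}D_\xi Y$ has columns $X_1,X_2$, we obtain
$$D_x(\partial_1F^1)(x)\,X_2=D_x(\partial_2F^1)(x)\,X_1 .$$

Put $A=A^1_a(x)$. At $x$, the real and imaginary parts of $\partial_kF^1$ have gradients $e_k$ and $RAe_k$. So the last identity says that $X$ and $AR^TX$ are symmetric. Since $RAR^T=(\det A)A^{-1}$, the second condition means $\operatorname{tr}(A^{-1}X)=0$. Hence $X=A^{1/2}NA^{1/2}$, where $N$ is symmetric and traceless, and therefore anticonformal.

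Put $A'=A^2_a(Y(a))$. The relation $A^1_a=\Phi_a^*A^2_a$ gives $D\Phi_a(x)=A'^{1/2}QA^{-1/2}$ with $Q$ conformal. Thus
$$D_\xi Y=A'^{1/2}\,QN\,A^{1/2}.$$
The eigenvalue ratios of $A$ and $A'$ are at most $\kappa$. So $\overline Y$ is a bounded $\kappa$-quasiregular function of $\zeta\in\mathbb C\setminus\{0\}$. By the removable singularity and Liouville theorems, it is constant.

*Step 3: conclusion.* Write $\Phi_a=\Phi$. By (7), $F^1_a-F^2_a\circ\Phi$ is independent of $a$. Its differential tends to zero as $a\to0$, by (6) and the bound $E\sigma_j\le CE^{1/\kappa}$ for $E\le1$. So its differential vanishes.

Comparing real and imaginary parts gives $\mathcal A_1(x,\xi)=\Phi^*\mathcal A_2(x,\xi)$ at $\xi=\xi(a)$, and hence at every $\xi\ne0$. The left side is a positive multiple of $\xi$, and the right side is a positive multiple of $(D\Phi^TD\Phi)^{-1}\xi$. So $\Phi$ is conformal. It fixes the circle, so it is the identity, and $\sigma_1=\sigma_2$. ∎

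## 6. Dimensions three and higher

The full-boundary case of the preprint [O1] can be stated as follows.

> **(U)** Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a smooth bounded domain. If two smooth symmetric positive definite matrices on $\overline\Omega$ have the same DtN map, then $A_1=\Phi^*A_2$ for a diffeomorphism $\Phi$ of $\overline\Omega$ fixing $\partial\Omega$ pointwise.

**Theorem 5.** *Assume (U), and let $\Omega$ be such a domain. Let $\sigma_j(x,|\xi|)\xi$, $j=1,2$, be saturating laws, smooth on $\overline\Omega\times\mathbb R^n$, with $|\nabla_x\sigma_j|\le\kappa$. If $\Lambda_1=\Lambda_2$, then $\sigma_1=\sigma_2$.*

*Proof.* For smooth $f$ the solutions are smooth [GT, Theorem 15.11], and they depend smoothly on finitely many parameters in $f$. Let $v^j_h=\partial_hu^j_f$. By (U), $A^1_f=\Phi_f^*A^2_f$ and
$$v^1_h=v^2_h\circ\Phi_f .\tag{8}$$

By linear Runge approximation and the maximum principle, the functions $v^j_h$ separate the points of $\overline\Omega$. At an interior point, their gradients and Hessians take all values allowed by the linear equation. Hence (8) shows that $\Phi_f(x)$ is continuous, and then smooth, in $x\in\Omega$ and in the parameters.

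Put $X_h=D\Phi_f^{-1}\partial_h\Phi_f$. Differentiating (8) and using the symmetry of second derivatives gives
$$\nabla v^1_h\cdot X_k=\nabla v^1_k\cdot X_h .$$
Therefore $X_h=S\nabla v^1_h$ for a smooth symmetric matrix $S(x)$ independent of $h$.

Fix $x$, and take $h$ with $\nabla v^1_h(x)=0$. Put $H=D^2v^1_h(x)$ and $A=A^1_f(x)$. Then $X_h(x)$, $\partial_hA^1_f(x)$ and $(\partial_hA^2_f)(\Phi_f(x))$ all vanish, and $DX_h(x)=SH$. Differentiating $A^1_f=\Phi_f^*A^2_f$ in the direction $h$ gives
$$SHA+AHS=\operatorname{tr}(SH)\,A\qquad\text{for all symmetric }H\text{ with }\operatorname{tr}(AH)=0 .$$
After a linear change of coordinates, $A=I$ and $S=\operatorname{diag}(s_1,\dots,s_n)$. Off-diagonal choices of $H$ give $s_i+s_k=0$ for $i\ne k$. Since $n\ge3$, $S=0$.

Thus $\Phi_f=\Phi_0$. This map is conformal and fixes the boundary, so it is the identity. Integrating along $t\mapsto tf$ gives $u^1_f=u^2_f=:u_f$ and $\mathcal A_1(x,\nabla u_f)=\mathcal A_2(x,\nabla u_f)$.

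Fix a nonconstant $f$. The proof of Lemma 2.1 shows that $t^{-1}u_{tf}$ converges in $H^1$ to a nonconstant solution for the Lipschitz conductivity $\lim_{E\to\infty}\sigma_1(x,E)$. By unique continuation, this solution is nonconstant on every ball $B\Subset\Omega$. So $\max_{\overline B}|\nabla u_{tf}|$ runs continuously from $0$ to $\infty$.

For each $E>0$, every such closed ball therefore contains a point where $\sigma_1(x,E)=\sigma_2(x,E)$. Continuity finishes the proof. ∎
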